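\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\Li}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\dth}{d_{Th}}
\newcommand{\ds}{d_{Th}^S}
\newcommand{\env}{\mathbf{Env}}
\newcommand{\Min}{\mathrm{Min}}

\title[Coalescence of Thurston geodesics]{Coalescence of geodesics of the Thurston metric on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
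Geodesics of the Thurston metric are far from unique. We show that this non-uniqueness dies out at a doubly exponential rate. If $\eta$ is a maximal measured lamination, then any two geodesic rays converging to $\eta$ are within distance $\exp(-ce^t)$ of each other at large times $t$. No ergodicity or recurrence is assumed, the rate is optimal, and the estimate is uniform for geodesics ending near $\eta$. It follows that, for almost every $\eta$, all geodesic rays converging to $\eta$ equidistribute in moduli space.

For an arbitrary minimal filling lamination, the envelopes ending at it converge at the same rate to an explicit tube of geodesic lines, parametrized by a product of associahedra. This describes the axes of pseudo-Anosov mapping classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Thurston's asymmetric metric \cite{Th} on Teichm\"uller space is geodesic. However, a typical pair of points is joined by so many geodesics that their union, the \emph{envelope}, has nonempty interior. Dumas, Lenzhen, Rafi and Tao \cite{DLRT} described envelopes for the once-punctured torus. Pan and Wolf \cite{PW} treated closed surfaces. They showed that an envelope is an iterated cone depending continuously on its endpoints, and they allowed the terminal point to lie on the Thurston boundary.

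The results of \cite{PW} are topological. They do not say how far apart two geodesics in an envelope are, or how rays from different points to the same boundary point compare. Indeed, \cite[Remark 6.5]{PW} notes that the basic property of a visual boundary, that each ray has an asymptotic companion issuing from any other base point, is not known for this metric.

In this paper we determine the asymptotic geometry of \emph{all} geodesics ending at a minimal filling lamination $\eta$. If the complementary regions of $\eta$ are triangles, as is the case almost everywhere, then all these geodesics merge at a doubly exponential rate. In general they merge up to a compact family of parameters, one associahedron for each complementary polygon.

The mechanism is as follows. On a surface close to $\eta$, any fixed closed geodesic runs exponentially close to the maximally stretched lamination. It must therefore be stretched at almost the maximal rate, and this pins down its length. The argument fails only where the curve crosses a complementary polygon of $\eta$ between non-adjacent sides, and those crossings account for the parameters. Convexity of length in shear coordinates then turns control of finitely many lengths into control of the metric.

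\subsection{Main results}
Let $S$ be a closed oriented surface of genus $g\ge2$, let $\T$ be its Teichm\"uller space, and let $\overline\T$ be the Thurston compactification. The Thurston metric and its symmetrization are
\begin{equation}\label{eq:dth}
\dth(X,Y)=\log\sup_\gamma\frac{\ell_Y(\gamma)}{\ell_X(\gamma)},\qquad
\ds(X,Y)=\max\{\dth(X,Y),\dth(Y,X)\},
\end{equation}
where $\gamma$ ranges over simple closed curves. Geodesics are directed and have unit speed.

For a boundary point $Y$ we choose a measured lamination $\zeta$ representing it and put $\ell_Y=i(\zeta,\cdot)$. For any $Y\in\overline\T$ define
\[
h_Y(Z)=\log\sup_\gamma\frac{\ell_Y(\gamma)}{\ell_Z(\gamma)}.
\]
This is the distance from $Z$ to $Y$ when $Y\in\T$, and a horofunction otherwise. It decreases at unit speed along every geodesic ending at $Y$, so it synchronizes these geodesics. The envelope $\env(X,Y)$ is the union of all geodesics from $X$ to $Y$. We write $h_\eta$ and $\env(X,\eta)$ when $Y$ is represented by $\eta$.

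A measured lamination is \emph{arational} if its support is minimal and its complementary regions are ideal polygons. It is \emph{maximal} if these polygons are all triangles. Almost every measured lamination is maximal.

\subsubsection{Coalescence}

\begin{theorem}[Coalescence]\label{thm:main}
Let $\eta$ be a maximal measured lamination and let $\mathscr K\subset\T$ be compact. There are a neighbourhood $U$ of $[\eta]$ in $\overline\T$ and constants $c,C>0$ with the following property. If $X,X'\in\mathscr K$ and $Y\in U$, and if $Z\in\env(X,Y)$ and $Z'\in\env(X',Y)$ satisfy $h_Y(Z)=h_Y(Z')$, then
\[
\ds(Z,Z')\le C\exp\big(-c\,e^{\dth(X,Z)}\big).
\]
\end{theorem}

Taking $X=X'$ shows that an envelope pointing in a typical direction has width at most $C\exp(-ce^t)$ at distance $t$ from its initial point, however long it is. The rate cannot be improved, apart from the value of $c$ (Proposition \ref{prop:sharp}). Taking $Y=[\eta]$ gives the following.

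\begin{corollary}[Asymptotic rays]\label{cor:rays}
Let $\eta$ be maximal and let $Z_t$ be a geodesic ray converging to $[\eta]$. A second geodesic ray $Z_t'$ satisfies $\ds(Z_t,Z'_t)\to0$, after a shift of time, if and only if it converges to $[\eta]$. In that case
\[
\ds(Z_t,Z_t')\le C\exp(-ce^t).
\]
In particular, exactly one harmonic stretch ray from each point of $\T$ is asymptotic to $Z_t$.
\end{corollary}

Let $\mathfrak m$ be Mirzakhani's probability measure on moduli space. Its density at $X$ with respect to the Weil--Petersson volume is proportional to the Thurston measure of $\{\lambda:\ell_X(\lambda)\le1\}$.

\begin{corollary}[Equidistribution]\label{cor:equi}
For almost every $[\eta]$, every geodesic ray $Z_t$ converging to $[\eta]$ satisfies
\[
\lim_{R\to\infty}\frac1R\int_0^RF(Z_t)\,dt=\int F\,d\mathfrak m
\]
for all continuous compactly supported functions $F$ on moduli space.
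\end{corollary}

In particular, from \emph{every} base point, almost every harmonic stretch ray of Pan and Wolf equidistributes.

\subsubsection{The shape of envelopes at infinity}
For $\kappa\ge3$, let $\A_\kappa$ be the set of symmetric arrays $a(j,k)$, indexed by distinct $j,k\in\mathbb Z/\kappa$, such that $a(j,j+1)=1$, all $a(j,k)\ge1$, and
\begin{equation}\label{eq:ptolemy}
a(j_1,j_3)\,a(j_2,j_4)=a(j_1,j_2)\,a(j_3,j_4)+a(j_1,j_4)\,a(j_2,j_3)
\end{equation}
for cyclically ordered indices. These are the real frieze patterns with all entries at least one. Thus $\A_3$ is a point and $\A_4$ is an arc.

Gunawan and Muller \cite{GM} proved that $\A_\kappa$ is homeomorphic to the associahedron of dimension $\kappa-3$. Its faces are obtained by setting $a=1$ on non-crossing diagonals, and its vertices are the integer friezes of Conway and Coxeter \cite{CC}. We use these facts only to interpret our results.

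For arational $\eta$, let $\A(\eta)$ be the product of the sets $\A_\kappa$ over the complementary polygons of $\eta$, where the indices label the \emph{sides} of the polygon. Given $a\in\A(\eta)$ and a closed geodesic $\gamma$, let $a(\gamma)$ be the product of the entries $a(j,k)$ over all arcs of $\gamma\setminus\eta$, an arc from side $j$ to side $k$ contributing $a(j,k)$. All but finitely many factors equal $1$. Finally, $\Lambda(X,\eta)$ denotes the maximally stretched lamination from $X$ to $\eta$ \cite[Section 6.3]{PW}.

\begin{theorem}[Limit shapes]\label{thm:tube}
Let $\eta$ be arational. There is a continuous map $M:\R\times\A(\eta)\to\T$ with the following properties.
\begin{enumerate}[(i)]
\item Each path $t\mapsto M(t,a)$ is a geodesic line converging to $[\eta]$, with $h_\eta(M(t,a))=-t$. If $\eta$ is not orientable, then $M$ is injective.
\item Let $X\in\T$. There are $c,C>0$ such that for every $Z\in\env(X,\eta)$, with $t=-h_\eta(Z)$, some $a\in\A(\eta)$ satisfies
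\[
\ds\big(Z,M(t,a)\big)\le C\exp(-ce^t).
\]
One can take $a(j,k)=1$ whenever a leaf of $\Lambda(X,\eta)$ crosses a polygon from side $j$ to side $k$.
\item For the same $a$ and every closed curve $\gamma$,
\[
\ell_Z(\gamma)=e^t\,i(\eta,\gamma)+2\log a(\gamma)+O\big(\exp(-c_\gamma e^t)\big),
\]
where $c_\gamma>0$ and the implied constant are independent of $Z\in\env(X,\eta)$.
\end{enumerate}
\end{theorem}

We call the image of $M$ the \emph{tube}. The first term in (iii) is the one that defines the Thurston compactification. So the theorem identifies the second term along every geodesic, and shows that the two terms together determine the surface up to a doubly exponentially small error.

\subsubsection{Axes of pseudo-Anosov classes}
Let $\phi$ be pseudo-Anosov, with dilatation $K$ and attracting lamination $\eta$. Put $\Min(\phi)=\{Z:\dth(Z,\phi Z)=\log K\}$. This is the union of the \emph{axes} of $\phi$, that is, of the geodesic lines which $\phi$ translates forward by $\log K$.

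\begin{corollary}[Axes]\label{cor:axes}
The map $M$ can be chosen so that the tube contains $\Min(\phi)$, with equality if $\phi$ fixes every side of every complementary polygon of $\eta$. If $\eta$ is maximal, then $\phi$ has exactly one axis. Otherwise some power of $\phi$ has uncountably many disjoint axes.
\end{corollary}

In particular, the maximality assumption in Theorem \ref{thm:main} cannot be weakened to arationality.

\begin{remark}
Theorem \ref{thm:tube}(ii) confines each individual envelope to the tube over a face of $\A(\eta)$. We do not claim that it fills this part of the tube. Boundary points that are not arational are treated only in so far as they lie in the neighbourhoods $U$ of Theorem \ref{thm:main}.
\end{remark}

\subsection{Related results}
For the Teichm\"uller metric, Masur \cite{Ma80} proved the asymptoticity of rays with a common uniquely ergodic vertical foliation. Corollary \ref{cor:rays} is the counterpart of this theorem.

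For the Thurston metric, Papadopoulos \cite{Pa} and Walsh \cite{Wa} showed that rays converge in $\overline\T$, and Th\'eret \cite{Te} compared stretch rays ending at multicurves. Lenzhen, Rafi and Tao \cite{LRT12} proved fellow travelling, at bounded distance, under a bounded combinatorics assumption. For subsurface projections of geodesics see \cite{LRT15,LMRT}. Bar-Natan \cite{BN} bounded the width of envelopes for the once-punctured torus and the four-punctured sphere. On the punctured torus, a doubly exponential term is visible in the explicit twist formulas of \cite{DLRT}. For recent work on the boundary and on unit spheres see \cite{JT,OP}.

Several ideas below have earlier sources. Thurston \cite[Section 10]{Th} exploited the exponential closeness of fellow travelling leaves to study unit spheres. Curves that follow the maximally stretched lamination are the horizontal curves of \cite{LRT15}; see also \cite[Lemma 2.3]{PW}. Optimal Lipschitz maps to trees are studied in \cite{PW22} and by Calderon and Tao \cite{CT}. Our tube is obtained by deforming the stretch lines of Thurston and of Calderon and Farre \cite{CF}, which are built from regular ideal polygons.

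\subsection{Organization of the paper}
Section \ref{sec:prelim} collects facts about geodesics, currents and dual trees. Section \ref{sec:stab} passes from lengths of individual curves to the metric. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:coal}. We construct the tube in Section \ref{sec:tube}, and prove Theorem \ref{thm:tube} and Corollary \ref{cor:axes} in Section \ref{sec:shape}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geodesics}\label{subsec:geod}
We recall the following from \cite[Section 8]{Th}. For $Z,W\in\T$ there is an $L$-Lipschitz map $Z\to W$ homotopic to the identity, where $L=e^{\dth(Z,W)}$. There is also a measured lamination $\Lambda$ with $\ell_W(\Lambda)=L\,\ell_Z(\Lambda)$. We say that such a $\Lambda$ is \emph{stretched} from $Z$ to $W$. The Lipschitz map takes each of its leaves onto the corresponding geodesic of $W$, multiplying arclength by $L$.

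Let $Z_t$ be a geodesic segment or ray. The laminations of unit length that are stretched from $Z_0$ to $Z_t$ form nested nonempty compact sets. So one of them is stretched along the whole geodesic. Moreover $e^{-t}\ell_{Z_t}$ is non-increasing. A ray converges to a boundary point $Y$ \cite[Theorem 6.28]{PW}. The limit of $e^{-t}\ell_{Z_t}$ is a multiple of $\ell_Y$, is at most $\ell_{Z_0}$, and equals $\ell_{Z_0}$ on a stretched lamination. Therefore
\begin{equation}\label{eq:limit}
e^{-t}\ell_{Z_t}\ \searrow\ e^{-h_Y(Z_0)}\ell_Y,\qquad h_Y(Z_t)=h_Y(Z_0)-t.
\end{equation}
Note also that $|h_Y(X)-h_Y(X')|\le\ds(X,X')$, and that closed balls of $\dth$ are compact.

\subsection{Geodesic currents}
We use the following results of Bonahon \cite{Bo88}. The intersection form on geodesic currents is continuous, and the currents of self-intersection zero are the measured laminations. A family of currents having bounded intersection with a filling curve system is precompact. Each $Z\in\T$ has a Liouville current $\Li_Z$ with $i(\Li_Z,\cdot)=\ell_Z$, and $i(\Li_Z,\Li_Z)$ does not depend on $Z$. The closure of these currents in the space of projective currents is $\overline\T$. For a boundary point $Y$, we let $\Li_Y$ be its chosen representative.

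\begin{definition}
A sequence $(Z_n,s_n)$ \emph{tends to} the measured lamination $\eta$ if $s_n\to\infty$ and $\Li_{Z_n}/s_n\to\eta$. A sequence of real numbers is \emph{negligible} if it is $O(e^{-cs_n})$ for some $c>0$. We write $u_n\approx v_n$ if $u_n-v_n$ is negligible.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $\eta$ be arational, let $X_n$ lie in a compact subset of $\T$, and let $Y_n\to[\eta]$ in $\overline\T$. Suppose that $Z_n\in\env(X_n,Y_n)$ and that $s_n=e^{\dth(X_n,Z_n)}\to\infty$. Let $\Lambda_n$ have unit length on $X_n$ and be stretched along a geodesic from $X_n$ through $Z_n$ to $Y_n$. Then, along a subsequence:
\begin{enumerate}[(i)]
\item $\Li_{Z_n}/s_n$ and $e^{-h_{Y_n}(X_n)}\Li_{Y_n}$ converge to the same positive multiple of $\eta$;
\item $\Lambda_n$ converges to a measured lamination $\Lambda$ with $i(\eta,\Lambda)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
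Put $y_n=e^{-h_{Y_n}(X_n)}\Li_{Y_n}$. On measured laminations we have
\[
i(y_n,\cdot)\le \ell_{Z_n}/s_n\le\ell_{X_n},
\]
and all three terms equal $1$ at $\Lambda_n$. Pass to a subsequence such that $y_n\to\eta'$, $\Li_{Z_n}/s_n\to\xi$ and $\Lambda_n\to\Lambda$. Then $\eta'$ is a multiple of $\eta$, and $\xi$ is a measured lamination because $s_n\to\infty$. In the limit,
\[
i(\eta',\cdot)\le i(\xi,\cdot),\qquad i(\eta',\Lambda)=i(\xi,\Lambda)=1.
\]
In particular $i(\eta',\xi)=0$, so $\xi$ has the same support as $\eta$. For two transverse measures on one minimal lamination, the inequality $i(\eta',\cdot)\le i(\xi,\cdot)$ implies $\eta'\le\xi$ as measures \cite[Section 6]{Wa}. The measure $\xi-\eta'$ has intersection zero with $\Lambda$, which crosses the minimal lamination carrying it. Hence $\xi=\eta'$.
\end{proof}

\subsection{The dual tree}
Let $\eta$ be arational, with lift $\tilde\eta$ to the universal cover. We identify complete geodesics with pairs of points of $\partial\pi_1(S)$. Whether two geodesics cross is then independent of the hyperbolic metric, and is an open condition.

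A leaf of $\tilde\eta$ is \emph{regular} if it is not a side of a complementary polygon. A regular leaf shares no endpoint with another leaf, and is a limit of regular leaves from both sides. A side of a polygon is a limit of regular leaves from outside the polygon.

The dual tree $T$ is the set of leaves of $\tilde\eta$, with the sides of each polygon identified. The distance between two points is the measure of the set of leaves separating them. We write $[m]$ and $[P]$ for the points given by a leaf $m$ and a polygon $P$. The directions at $[P]$ correspond to the sides of $P$.

For a geodesic $A$, the leaves crossing $A$ form an interval $T_A\subset T$. If $A$ is the axis of $\gamma\in\pi_1(S)$, then $T_A$ is the axis of $\gamma$ in $T$, and for all $y\in T$
\begin{equation}\label{eq:tree}
d_T(y,\gamma y)=i(\eta,\gamma)+2d_T(y,T_A).
\end{equation}
A point of $T_A$ is \emph{straight} unless it is $[P]$ for a polygon $P$ which $A$ enters and leaves through non-adjacent sides. Up to the action of $\gamma$ there are finitely many non-straight points, because each of them forces $A$ to cross a fixed compact part of a polygon. If $\eta$ is maximal, there are none.

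\begin{lemma}\label{lem:cover}
Let $\Lambda$ be a geodesic lamination with a leaf that crosses $\eta$.
\begin{enumerate}[(i)]
\item Any two adjacent sides of a polygon of $\tilde\eta$ are crossed by a common leaf of $\tilde\Lambda$.
\item If $A$ is the axis of an element of $\pi_1(S)$ and $x\in T_A$ is straight, then for some leaf $l$ of $\tilde\Lambda$ the point $x$ is interior to the interval $T_A\cap T_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a short arc of a leaf of $\Lambda$ that crosses $\eta$ at its midpoint. By minimality, every half-leaf of $\eta$ crosses the middle third of this arc infinitely often. Two asymptotic half-leaves eventually cross the arc together, which proves (i).

In (ii), the point $x$ is given either by a regular leaf or by two adjacent sides. In both cases some leaf $l$ of $\tilde\Lambda$ crosses the leaves in question. Then $l$ and $A$ both cross all nearby leaves on either side.
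\end{proof}

\subsection{Corridors}
Two distinct regular leaves move far apart as the surface tends to $\eta$, and the geodesics running between them are squeezed together.

\begin{lemma}\label{lem:corridor}\leavevmode
\begin{enumerate}[(i)]
\item Suppose that $(Z_n,s_n)$ tends to an arational $\eta$, and let $m\neq m'$ be regular leaves. There is $c>0$ such that $d_{\tilde Z_n}(m,m')\ge cs_n$ for large $n$.
\item There is a universal constant $C_0$ with the following property. Let two geodesics $A,G$ in $\mathbb H^2$ both cross the disjoint geodesics $m$ and $m'$. If $p\in A$ lies between $m$ and $m'$, at distance at least $D\ge C_0$ from each, then $d(p,G)\le C_0e^{-D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The geodesics separating $m$ from $m'$ form an open box. Its Liouville measure is $2\log\cosh(d/2)\le d$, where $d$ is the distance from $m$ to $m'$. Its $\eta$-measure is positive, and mass of open sets is lower semicontinuous under weak convergence.

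(ii) Seen from $p$, the boundary arcs beyond $m$ and beyond $m'$ have angular size $O(e^{-D})$. Each contains one endpoint of $A$ and one endpoint of $G$. So the endpoints of $G$ are antipodal up to $O(e^{-D})$.
\end{proof}

\section{From lengths to distances}\label{sec:stab}

In this section we show that, near an arational lamination, negligible errors in the lengths of individual curves produce only a negligible error in the metric.

\subsection{Shear coordinates}
Fix a pants decomposition $\alpha_1,\dots,\alpha_N$, where $N=3g-3$. Complete it to a maximal lamination by adding finitely many spiralling leaves. The shear coordinates of this lamination have the following properties. Items (i) and (ii) are due to Thurston \cite{Th} and Bonahon \cite{Bo96}, and (iii) to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS}.

\begin{theorem}\label{thm:shear}
After a linear change, the shear coordinates identify $\T$ with the cone of points $x=(\ell,\tau)\in\R_{>0}^N\times\R^N$, in such a way that:
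\begin{enumerate}[(i)]
\item $\ell_j$ is the length of $\alpha_j$, and translation by $ue_j$ in the coordinate $\tau_j$ is the twist of length $u$ along $\alpha_j$;
\item the paths $t\mapsto e^tx$ are stretch lines, so that $\ell_{sx}(\gamma)\le s\,\ell_x(\gamma)$ for $s\ge1$;
\item $x\mapsto\ell_x(\gamma)$ is convex for every simple closed curve $\gamma$.
\end{enumerate}
\end{theorem}

Choose a simple closed curve $\beta_j$ that crosses $\alpha_j$ and no other pants curve. Its length does not depend on $\tau_k$ for $k\ne j$. It also satisfies the standard twisting estimate (see \cite[Lemma 7.1]{BS})
\begin{equation}\label{eq:twist}
\ell_x(\beta_j)+\ell_{x+ue_j}(\beta_j)\ge|u|.
\end{equation}

\subsection{Stability}

\begin{proposition}\label{prop:stab}
Suppose that $(Z_n,s_n)$ and $(Z_n',s_n)$ both tend to arational laminations, and that $\ell_{Z_n}(\gamma)\approx\ell_{Z_n'}(\gamma)$ for each simple closed curve $\gamma$. Then $\ds(Z_n,Z_n')\approx0$.
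\end{proposition}

\begin{proof}
Let $x_n=(\ell^n,\tau^n)$ and $x_n'=(\ell'^n,\tau'^n)$ be the coordinates of the two surfaces. Fix a base surface $X_*$. We take $n$ large throughout, and constants do not depend on $n$.

\textbf{Step 1: a box containing the surfaces.} The ratios $\ell_j^n/s_n$ have positive limits. By \eqref{eq:twist} and Theorem \ref{thm:shear}(ii),
\[
|\tau_j^n|\le\ell_{x_n}(\beta_j)+\ell_{(\ell^n,0)}(\beta_j)\le\ell_{x_n}(\beta_j)+s_n\,\ell_{(\ell^n/s_n,0)}(\beta_j)\le Cs_n.
\]
The same holds for $x_n'$. So both points lie in $s_nQ$, where $Q=[B^{-1},B]^N\times[-B,B]^N$ for some $B$.

\textbf{Step 2: a Lipschitz bound.} Let $Q'$ be a compact box in the cone that contains $Q$ in its interior. On $Q'$ we have $\ell_x(\gamma)\le C\ell_{X_*}(\gamma)$ for all $\gamma$. So on $s_nQ'$ we have $0\le\ell_x(\gamma)\le Cs_n\ell_{X_*}(\gamma)$. By convexity,
\begin{equation}\label{eq:lip}
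|\ell_x(\gamma)-\ell_{x'}(\gamma)|\le C\,\ell_{X_*}(\gamma)\,|x-x'|\qquad(x,x'\in s_nQ),
\end{equation}
where $C$ is independent of the simple closed curve $\gamma$.

\textbf{Step 3: the coordinates are close.} By hypothesis $\ell^n\approx\ell'^n$. For the twists, choose $B'$ such that $\ell_x(\beta_j)\le B's_n$ on $s_nQ$, and fix an integer $k\ge4BB'$. Let $\beta_j'$ be the image of $\beta_j$ under the power of the Dehn twist about $\alpha_j$ for which
\[
\ell_x(\beta_j')=\ell_{x+k\ell_je_j}(\beta_j).
\]
For $x\in s_nQ$, the function $\psi(u)=\ell_{x+ue_j}(\beta_j)$ is convex. Hence, by \eqref{eq:twist},
\[
\frac{\partial\ell_x(\beta_j')}{\partial\tau_j}=\psi'(k\ell_j)\ge\frac{\psi(k\ell_j)-\psi(0)}{k\ell_j}\ge1-\frac{2B's_n}{k\ell_j}\ge\frac12 .
\]
The length of $\beta_j'$ does not depend on the other twists. Comparing $x_n$ and $x_n'$ with the point $(\ell^n,\tau'^n)\in s_nQ$ and using \eqref{eq:lip}, we get
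\[
|\tau_j^n-\tau_j'^n|\le2\,|\ell_{x_n}(\beta_j')-\ell_{x_n'}(\beta_j')|+C|\ell^n-\ell'^n|.
\]
Thus $|x_n-x_n'|\approx0$.

\textbf{Step 4: relative errors.} Fix a finite filling system $\Gamma$ of simple closed curves. Then $\ell_{X_*}(\gamma)\le C\,i(\gamma,\Gamma)$ and $\ell_{Z_n}(\Gamma)\le Cs_n$. Let $\delta_n$ be the minimum of $1$ and the systole of $Z_n$. Two geodesic arcs on $Z_n$ of length at most $\delta_n/4$ cross at most once. Cutting $\gamma$ and $\Gamma$ into such arcs gives
\begin{equation}\label{eq:reverse}
\ell_{X_*}(\gamma)\le Cs_n\delta_n^{-2}\,\ell_{Z_n}(\gamma).
\end{equation}

We claim that $\log(1/\delta_n)=o(s_n)$. Consider the indices with $\delta_n<1$, and let $\gamma_n$ be a shortest curve on $Z_n$. Its collar has width at least $\log(1/\delta_n)$, so
\[
i(\gamma_n,\Gamma)\log(1/\delta_n)\le\ell_{Z_n}(\Gamma)\le Cs_n.
\]
Every fixed curve has length tending to infinity on $Z_n$, since the limit is arational. Hence $i(\gamma_n,\Gamma)\to\infty$, which proves the claim.

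By \eqref{eq:lip} and \eqref{eq:reverse},
\[
\sup_\gamma\left|\frac{\ell_{Z_n'}(\gamma)}{\ell_{Z_n}(\gamma)}-1\right|\le Cs_n\delta_n^{-2}|x_n-x_n'|,
\]
and the right side is negligible.
\end{proof}

\section{Coalescence}\label{sec:coal}

This section contains the proofs of Theorem \ref{thm:main}, of its two corollaries, and of the sharpness of the rate.

\subsection{Almost geodesic chains}
Write $(x|y)_o=\frac12\big(d(x,o)+d(y,o)-d(x,y)\big)$. Nica and \v Spakula \cite{NS} proved that, for any four points of $\mathbb H^2$,
\begin{equation}\label{eq:strong}
e^{-(x|y)_o}\le e^{-(x|z)_o}+e^{-(z|y)_o}.
\end{equation}

\begin{lemma}\label{lem:chain}
Let $\omega\ge0$ and $D\ge2$. Suppose that $y_0,y_1,\dots\in\mathbb H^2$ satisfy $(y_{k-1}|y_{k+1})_{y_k}\le\omega$ and $d(y_k,y_{k+1})\ge2\omega+D$ for all $k$. Then
\[
d(y_0,y_{k+1})\ge d(y_0,y_k)+d(y_k,y_{k+1})-2\omega-4e^{1-D}.
\]
\end{lemma}

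\begin{proof}
Put $\omega_k=(y_0|y_{k+1})_{y_k}$. We must show that $\omega_k\le\omega+2e^{1-D}$. We have $\omega_0=0$. If the bound holds for $k-1$, then $\omega_{k-1}\le\omega+1$, and so
\[
(y_0|y_{k-1})_{y_k}=d(y_{k-1},y_k)-\omega_{k-1}\ge\omega+D-1.
\]
Now \eqref{eq:strong} gives $e^{-\omega}\le e^{-\omega}e^{1-D}+e^{-\omega_k}$. Hence $\omega_k\le\omega-\log(1-e^{1-D})\le\omega+2e^{1-D}$.
\end{proof}

\subsection{Every curve is almost maximally stretched}

\begin{proposition}\label{prop:stretched}
Suppose that $(Z_n,s_n)$ tends to a maximal lamination $\eta$, and that $\Lambda_n\to\Lambda$ are measured laminations with $i(\eta,\Lambda)>0$. For each simple closed curve $\gamma$ there is a negligible sequence $\epsilon_n$ such that the following holds for large $n$. If $W\in\T$ and $\Lambda_n$ is stretched from $Z_n$ to $W$, then
\[
0\le\ell_{Z_n}(\gamma)-e^{-\dth(Z_n,W)}\ell_W(\gamma)\le\epsilon_n.
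\]
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{eq:dth}. Let $A$ be the axis of $\gamma$. Every point of $T_A$ is straight, so by Lemma \ref{lem:cover} the interiors of the intervals $T_A\cap T_l$, for $l$ a leaf of $\tilde\Lambda$, cover $T_A$. Since $T_A/\langle\gamma\rangle$ is compact, we can choose regular leaves $m_k$, $k\in\mathbb Z$, with these properties:
\begin{itemize}
\item they cross $A$ in order, and $m_{k+N}=\gamma m_k$ for some $N\ge1$;
\item for each $k$, some leaf of $\tilde\Lambda$ crosses both $m_{k-2}$ and $m_{k+2}$.
\end{itemize}
Each leaf of $\tilde\Lambda$ is a limit of leaves of $\tilde\Lambda_n$. So for large $n$ and all $k$, some leaf $l_k$ of $\tilde\Lambda_n$ crosses $m_{k-2}$ and $m_{k+2}$.

Realize all these geodesics in $\tilde Z_n$ and put $p_k=A\cap m_k$. By Lemma \ref{lem:corridor}, there is $c>0$ such that consecutive leaves $m_k$ are at distance at least $D=cs_n$. By the same lemma, the points $p_{k-1},p_k,p_{k+1}$ lie within $\epsilon=C_0e^{-D}$ of $l_k$.

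Put $L=e^{\dth(Z_n,W)}\ge1$. Let $f:\tilde Z_n\to\tilde W$ be an equivariant $L$-Lipschitz map, and put $y_k=f(p_k)$. Since $f$ multiplies distances on each $l_k$ by $L$,
\[
L\big(d(p_j,p_k)-4\epsilon\big)\le d(y_j,y_k)\le L\,d(p_j,p_k)\qquad\text{for }|j-k|\le2.
\]
Hence $(y_{k-1}|y_{k+1})_{y_k}\le2L\epsilon$. Also $d(y_k,y_{k+1})\ge4L\epsilon+D/2$ once $n$ is large, independently of $L$.

Apply Lemma \ref{lem:chain} with $\omega=2L\epsilon$ and with $D/2$ in place of $D$. As $\ell_W(\gamma)=\lim_{j}d(y_0,y_{jN})/j$, we obtain
\[
\ell_W(\gamma)\ge L\,\ell_{Z_n}(\gamma)-8NL\epsilon-4Ne^{1-D/2}.
\]
Divide by $L$ and take $\epsilon_n=8N\epsilon+4Ne^{1-D/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails. Then there are $X_n,X_n'\in\mathscr K$, points $Y_n\to[\eta]$, and $Z_n\in\env(X_n,Y_n)$, $Z_n'\in\env(X_n',Y_n)$ with $h_{Y_n}(Z_n)=h_{Y_n}(Z_n')$, such that
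\begin{equation}\label{eq:contra}
\ds(Z_n,Z_n')>n\,e^{-s_n/n},\qquad\text{where }s_n=e^{\dth(X_n,Z_n)}.
\end{equation}
The numbers $\dth(X_n,Z_n)$ and $\dth(X_n',Z_n')$ differ by $h_{Y_n}(X_n)-h_{Y_n}(X_n')$, which is bounded. If $s_n$ had a bounded subsequence, the corresponding points would stay in a compact set, contrary to \eqref{eq:contra}. So $s_n\to\infty$.

Apply Lemma \ref{lem:limit} to both sequences. Along a subsequence, $(Z_n,s_n)$ and $(Z_n',s_n)$ tend to positive multiples of $\eta$, and the laminations stretched along the two geodesics have limits that cross $\eta$.

Now apply Proposition \ref{prop:stretched}. If $Y_n\in\T$, take $W=Y_n$. Otherwise let $W$ go to infinity along the ray and use \eqref{eq:limit}. In both cases we find, for each simple closed curve $\gamma$,
\[
\ell_{Z_n}(\gamma)\approx e^{-h_{Y_n}(Z_n)}\ell_{Y_n}(\gamma)=e^{-h_{Y_n}(Z_n')}\ell_{Y_n}(\gamma)\approx\ell_{Z_n'}(\gamma).
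\]
By Proposition \ref{prop:stab}, $\ds(Z_n,Z_n')$ is negligible. This contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rays}]
If $\ds(Z_t,Z_t')\to0$, the two rays have the same projective limit. Conversely, suppose that both converge to $[\eta]$. Shift time so that $h_\eta(Z_t)=h_\eta(Z_t')$, and apply Theorem \ref{thm:main} with $Y=[\eta]$. The last assertion holds because exactly one harmonic stretch ray from a given point converges to $[\eta]$ \cite[Theorem 6.1]{PW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
Consider pairs $(X,\lambda)$, where $\lambda$ is a maximal measured lamination of unit length on $X$. Assign to such a pair the quadratic differential whose horizontal foliation is $\lambda$ and whose vertical foliation is the horocyclic foliation. By Mirzakhani \cite{Mi}, this assignment identifies the Masur--Veech probability measure with a measure on pairs that projects to $\mathfrak m$. It takes stretch lines to Teichm\"uller geodesics \cite[Theorem B]{CF}.

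The Teichm\"uller flow is ergodic \cite{Ma82,Ve}. So for almost every differential, the corresponding stretch ray equidistributes with respect to $\mathfrak m$. This ray converges to the vertical foliation \cite{Pa}. Locally, the Masur--Veech measure is in the class induced by the product of two Thurston measures. Hence almost every $[\eta]$ is maximal and is the endpoint of at least one equidistributed ray. By Corollary \ref{cor:rays} and the uniform continuity of $F$, all other rays converging to $[\eta]$ have the same averages.
\end{proof}

\subsection{Sharpness of the rate}

\begin{proposition}\label{prop:sharp}
Let $\eta$ be maximal. There are three geodesic rays converging to $[\eta]$, parametrized by $t=-h_\eta$, whose points at time $t$ form a set of $\ds$-diameter at least $\exp(-Ce^t)$, for some $C$ and all large $t$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a simple closed curve. Complete it to a maximal lamination with finitely many leaves. There is a stretch line along this lamination with horocyclic foliation $e^t\eta$ at time $t$ \cite[Section 9]{Th}. This line $Z^\alpha_t$ converges to $[\eta]$ \cite{Pa}, and on it $\alpha$ has length exactly $e^ti(\eta,\alpha)$.

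Take $\alpha$ and $\beta$ that cross once. The trace identity shows that one of the two curves $\gamma$ obtained by resolving the crossing has $i(\eta,\gamma)=i(\eta,\alpha)+i(\eta,\beta)$. Let $x,y,z$ be the values of $2\cosh(\ell/2)$ on $\alpha,\beta,\gamma$. On any hyperbolic surface, $x^2+y^2+z^2-xyz\le0$. If the three lengths were exactly $e^ti(\eta,\cdot)$, this expression would equal $4$.

For lengths of size $O(e^t)$, the derivatives of the expression with respect to the lengths are at most $\exp(C'e^t)$. So on $Z_t^\alpha$, the length of $\beta$ or of $\gamma$ differs from $e^ti(\eta,\cdot)$ by at least $\exp(-C''e^t)$. Now compare $Z_t^\alpha$ with $Z_t^\beta$ or with $Z^\gamma_t$.
\end{proof}

\section{Friezes and the tube}\label{sec:tube}

From now on $\eta$ is arational. In this section we construct the map $M$ and prove Theorem \ref{thm:tube}(i).

\subsection{Decorated polygons}
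A \emph{decorated polygon} is an ideal polygon with a horoball $H_j$ at each vertex. Put $b(j,k)=e^{\delta/2}$, where $\delta$ is the signed distance between $H_j$ and $H_k$. By Penner \cite{Pe}, this identifies the decorated $\kappa$-gons with the positive solutions of \eqref{eq:ptolemy}. Moreover, the horocycle $\partial H_j$ meets the triangle with vertices $j,k,k'$ in an arc of length $b(k,k')/b(j,k)b(j,k')$.

Thus $a\in\A_\kappa$ corresponds to a decorated polygon $P(a)$ whose horoballs have disjoint interiors, consecutive horoballs being tangent. The regular polygon, symmetrically decorated, lies in $\A_\kappa$ and has all diagonal entries greater than $1$. So $\A_\kappa$ has dimension $\kappa-3$.

\begin{lemma}\label{lem:frieze}
The set $\mathcal B_\kappa$ of solutions of \eqref{eq:ptolemy} with all $b(j,k)\ge1/2$ and all $b(j,j+1)\le2$ is compact. In particular $\A_\kappa$ is compact.

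Let $\mathcal D$ be a set of pairs containing all pairs $\{j,j+1\}$, and suppose that the face $\mathcal F=\{a\in\A_\kappa:a=1\text{ on }\mathcal D\}$ is nonempty. There are $C,\theta>0$ such that any $b\in\mathcal B_\kappa$ with $b\ge1-\epsilon$ everywhere and $b\le1+\epsilon$ on $\mathcal D$ lies within $C\epsilon^\theta$ of $\mathcal F$.
\end{lemma}

\begin{proof}
Compute the length of the horocyclic arc at the vertex $j$ using the fan of triangles at that vertex. This gives
\[
\frac{b(j-1,j+1)}{b(j-1,j)\,b(j,j+1)}=\sum_{k\neq j-1,j}\frac{b(k,k+1)}{b(j,k)\,b(j,k+1)}\le8(\kappa-2).
\]
So the entries $b(j-1,j+1)$ are bounded. By \eqref{eq:ptolemy}, $b(k,j+1)\le2\,b(k,j)\,b(j-1,j+1)$, and induction bounds all the entries. The second assertion is the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} on the compact semialgebraic set $\mathcal B_\kappa$.
\end{proof}

\subsection{Calibrations}

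\begin{definition}
Let $\Lambda$ be a geodesic lamination each of whose leaves $l$ determines a complete line $T_l$ in the dual tree $T$ of $\eta$. A \emph{calibration} of $Z\in\T$ along $\Lambda$ at scale $s$ is an equivariant $(1/s)$-Lipschitz map $f:\tilde Z\to T$ that maps each leaf $l$ of $\tilde\Lambda$ onto $T_l$, dividing distances by exactly $s$.
\end{definition}

We will use two kinds of calibrations. The first comes from Pan and Wolf. By \cite[Proposition 6.11 and Remark 6.13]{PW}, every $Z\in\T$ has a calibration along $\Lambda(Z,\eta)$ at scale $e^{-h_\eta(Z)}$. By \cite[Lemma 6.22]{PW}, $\Lambda(X,\eta)\subset\Lambda(Z,\eta)$ whenever $Z\in\env(X,\eta)$. Therefore
\begin{equation}\label{eq:calib}
\text{every }Z\in\env(X,\eta)\text{ has a calibration along }\Lambda(X,\eta)\text{ at scale }e^{-h_\eta(Z)}.
\end{equation}

The second comes from regular polygons. There is a quadratic differential $q$ with vertical foliation $\eta$ and no vertical saddle connections \cite[Section 2]{CF}. After a generic shear preserving $\eta$, it has no horizontal saddle connections either. Let $\lambda$ be its horizontal lamination, which is then arational. The polygons of $\lambda$ and of $\eta$ both correspond to the zeros of $q$. The vertices of a polygon of $\lambda$ correspond to the horizontal prongs, and hence to the sides of the associated polygon of $\eta$.

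In a decorated polygon $P(a)$, each horoball cuts out a \emph{spike}. It has coordinates $(w,v)\in[0,\infty)\times[0,1]$, in which the metric is $dw^2+\rho^2e^{-2w}dv^2$. We call $w$ the \emph{depth} and $\rho$ the \emph{width}. The rest of the polygon is its \emph{core}.

We use the following result of Calderon and Farre \cite[Theorem B and Section 15]{CF}, which is due to Thurston when the polygons are triangles. For each $t\in\R$ there is a surface $X_t$ which $\lambda$ cuts into regular ideal polygons, and whose horocyclic foliation is $e^t\eta$. For $u\ge0$ there is an $e^u$-Lipschitz \emph{stretch map} $X_t\to X_{t+u}$. It is the identity on cores, and is $(w,v)\mapsto(e^uw,v)$ on spikes. Collapsing the cores and the leaves of the horocyclic foliation gives a calibration of $X_t$ along $\lambda$ at scale $e^t$.

\subsection{Construction of the tube}
The surface $M(t,a)$ is obtained from $X_t$ by replacing each regular polygon with the corresponding $P(a)$. To do this, choose a bi-Lipschitz homeomorphism from the regular polygon to $P(a)$ that preserves depth along the sides and preserves both coordinates on $\{w\ge1\}$. The remaining part of $P(a)$ is a compact disc with corners, which varies smoothly with $a$. By compactness of $\A_\kappa$, the bi-Lipschitz constants can be taken uniformly bounded. Pull back the metrics of the polygons $P(a)$ to $X_t\setminus\lambda$.

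We check that this defines a hyperbolic structure on $S$. Since $\lambda$ is minimal, a point on a non-boundary leaf has a flow box that meets the polygons only at depth greater than $1$. Let $y$ be arclength along one horocyclic leaf of the box, and let $x$ be the signed distance from that leaf. The lamination meets this leaf in a null set, and the metric of $X_t$ in the box is
\begin{equation}\label{eq:box}
dx^2+e^{2\sigma(y)x}dy^2,\qquad\sigma(y)=\pm1\text{ almost everywhere}.
\end{equation}
Conversely, any metric of this form with $\sigma$ measurable is hyperbolic. Indeed, it is the hyperbolic metric in normal coordinates along a $C^{1,1}$ curve of geodesic curvature $\sigma$.

Our modification multiplies $dy$ by a ratio of widths. This ratio is a measurable function of $y$, bounded above and below. After reparametrizing $y$, the new metric again has the form \eqref{eq:box}. At a point of a boundary leaf, the same argument applies on one side, and there is a hyperbolic polygon on the other. The two sides are glued isometrically along a geodesic.

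We thus obtain a point $M(t,a)\in\T$, which does not depend on the chosen homeomorphisms. The lamination $\lambda$ is geodesic on $M(t,a)$. The identity map $X_t\to M(t,a)$ is uniformly bi-Lipschitz and preserves arclength along $\lambda$.

\begin{proposition}\label{prop:model}
The map $M$ is continuous and has the following properties.
\begin{enumerate}[(i)]
\item $M(t,a)$ has a calibration along $\lambda$ at scale $e^t$, and $h_\eta(M(t,a))=-t$.
\item The path $t\mapsto M(t,a)$ is a geodesic line.
\item If $t_n\to\infty$ and $a_n\in\A(\eta)$, then $(M(t_n,a_n),e^{t_n})$ tends to $\eta$.
\item If $M(t,a)=M(t',a')$, then $t=t'$. Moreover, either $a=a'$, or $\eta$ is orientable and $a'$ is obtained from $a$ by moving all horoballs a common distance, inwards or outwards according to an orientation of $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define the calibration and the stretch map $M(t,a)\to M(t+u,a)$ by the same rules as before, using the cores and spikes of $P(a)$. These maps agree with those of $X_t$ on $\lambda$ and at depth at least $1$, so they are Lipschitz. Away from a null set their local Lipschitz constants are at most $e^{-t}$ and $e^u$ respectively. Hence these are global Lipschitz constants.

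The calibration gives $\ell_{M(t,a)}\ge e^ti(\eta,\cdot)$, and we have $\ell_{M(t,a)}(\lambda)=e^ti(\eta,\lambda)$. This proves (i) and (ii). When $a'$ is close to $a$, we may choose the homeomorphisms so that the induced maps $P(a)\to P(a')$ are almost isometric. Together with (ii), this proves continuity.

(iii) Let $\gamma$ be a closed curve and let $\epsilon>0$. On $X_0$, represent $\gamma$ by a finite concatenation of two kinds of arcs. Those of the first kind lie in $\lambda$ and have total length at most $i(\eta,\gamma)+\epsilon$. Those of the second kind lie in horocyclic leaves or in cores. The stretch map $X_0\to X_t$ multiplies the lengths of the first kind by $e^t$, and does not lengthen the second kind. Passing to $M(t,a)$, we get
\[
e^ti(\eta,\gamma)\le\ell_{M(t,a)}(\gamma)\le e^t\big(i(\eta,\gamma)+\epsilon\big)+C_{\gamma,\epsilon},
\]
uniformly in $a$ and in $t\ge0$.

(iv) By (i), $t=t'$. The surface then has two calibrations $f,f'$ along $\lambda$ at the same scale. They are at bounded distance, so on each leaf $l$ they differ by a translation of $T_l$. The function $d_T(f(p),f'(p))$ on $\lambda$ is continuous and constant along leaves. By minimality it is constant.

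A calibration determines the decorations: the horocycles of a polygon pass through those points of its sides that map to the associated branch point of $T$. So if the constant is zero, then $a=a'$. Otherwise the direction of translation is a continuous orientation of $\lambda$. Then $q$ is the square of an abelian differential, so $\eta$ is orientable, and the horoballs are shifted as stated.
\end{proof}

This proves Theorem \ref{thm:tube}(i).

\section{The shape of envelopes at infinity}\label{sec:shape}

We now attach a frieze to any calibrated surface near $\eta$, and show that it determines all lengths up to a negligible error.

Throughout Sections \ref{subsec:locate} and \ref{subsec:expand}, the sequence $(Z_n,s_n)$ tends to $\eta$, and $f_n$ is a calibration of $Z_n$ at scale $s_n$ along a fixed lamination $\Lambda$. For a leaf $l$ of $\tilde\Lambda$ and $x\in T_l$, let $l_n(x)\in\tilde Z_n$ be the point of $l$ that $f_n$ maps to $x$.

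\subsection{Locating points on leaves}\label{subsec:locate}

\begin{lemma}\label{lem:locate}
Let $l$ be a leaf of $\tilde\Lambda$ and let $x\in T_l$.
\begin{enumerate}[(i)]
\item Let $m$ be a regular leaf of $\tilde\eta$ crossing $l$, with $[m]\neq x$. There is $c>0$ such that, for large $n$, the point $l_n(x)$ lies on the side of $m$ corresponding to $x$, at distance at least $cs_n$ from $m$.
\item If $G$ is a geodesic and $x$ is interior to $T_l\cap T_G$, then $d(l_n(x),G)\approx0$.
\item If $l'$ is a leaf of $\tilde\Lambda$ and $x$ is interior to $T_l\cap T_{l'}$, then $d(l_n(x),l'_n(x))\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be any regular leaf crossing $l$, and let $p_n=l\cap m\in\tilde Z_n$. We first show that
\begin{equation}\label{eq:locate}
f_n(p_n)\to[m].
\end{equation}
Given $\epsilon>0$, choose regular leaves $m_{-2},m_{-1},m,m_1,m_2$ that cross $l$ in this order and lie within $\epsilon$ of $[m]$ in $T$. Axes of elements of $\pi_1(S)$ are dense among geodesics. So the axis $B$ of some element $\beta$ crosses $m_{\pm1}$ but neither of $m_{\pm2}$. Then $T_B\cap T_l$ is a nonempty interval within $\epsilon$ of $[m]$.

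By Lemma \ref{lem:corridor}, $d(p_n,B)\to0$. Hence
\[
d_T\big(f_n(p_n),\beta f_n(p_n)\big)\le\frac{\ell_{Z_n}(\beta)+o(1)}{s_n}\longrightarrow i(\eta,\beta).
\]
By \eqref{eq:tree}, $d_T(f_n(p_n),T_B)\to0$. Since $f_n(p_n)\in T_l$, its distance to $T_B\cap T_l$ also tends to zero. As $\epsilon$ is arbitrary, \eqref{eq:locate} follows.

(i) Choose a regular leaf $m'$ with $[m']$ strictly between $[m]$ and $x$. By \eqref{eq:locate}, $m'$ separates $l_n(x)$ from $m$ for large $n$. Now apply Lemma \ref{lem:corridor}(i).

(ii) Choose regular leaves on either side of $x$ that cross both $l$ and $G$. Then apply (i) and Lemma \ref{lem:corridor}(ii).

(iii) By (ii), there is $p\in l'$ with $d(p,l_n(x))\approx0$. Moreover
\[
d(p,l_n'(x))=s_n\,d_T(f_n(p),x)\le d(p,l_n(x)).\qedhere
\]
\end{proof}

\subsection{The frieze and the expansion of lengths}\label{subsec:expand}
Let $P$ be a polygon of $\tilde\eta$ with sides $m_j$, $j\in\mathbb Z/\kappa$. By Lemma \ref{lem:cover}(i), there are leaves $l^j$ of $\tilde\Lambda$ crossing $m_j$ and $m_{j+1}$. Fix such leaves, equivariantly in $P$.

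Let $\xi_j$ be the endpoint of $l^j$ lying beyond $m_j$. The points $\xi_j$ are distinct and cyclically ordered. Let $H_j\subset\tilde Z_n$ be the horoball at $\xi_j$ whose boundary passes through $l^j_n([P])$. This gives a decorated polygon, and hence a positive solution $b_n$ of \eqref{eq:ptolemy}. We define $b_n(\gamma)$ as the product of the entries $b_n(j,k)$ over the non-straight passages of $\gamma$.

\begin{proposition}\label{prop:expand}\leavevmode
\begin{enumerate}[(i)]
\item There is a negligible sequence $\epsilon_n$ such that $b_n(j,k)\ge1-\epsilon_n$ for all $j\ne k$. If a leaf of $\tilde\Lambda$ crosses both $m_j$ and $m_k$, in particular if $k=j+1$, then $b_n(j,k)\approx1$.
\item For every closed curve $\gamma$, we have $\ell_{Z_n}(\gamma)\approx s_n\,i(\eta,\gamma)+2\log b_n(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $r>0$, let $x_j\in T_{l^j}$ be the point at distance $r$ from $[P]$ in the direction of $m_j$. Put $p_j=l_n^j(x_j)$. This point lies at depth $rs_n$ in $H_j$. Any geodesic $G$ that crosses $m_j$ also crosses all nearby leaves outside $P$. So $x_j$ is interior to $T_{l^j}\cap T_G$ once $r$ is small. Only finitely many $G$ occur below, up to the action of $\pi_1(S)$, and we fix $r$ small enough for all of them.

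The geodesic from $\xi_j$ to $\xi_k$ crosses $m_j$ and $m_k$. By Lemma \ref{lem:locate}(i) and (ii), it passes within negligible distance of $p_j$ and then of $p_k$. Therefore
\begin{equation}\label{eq:diag}
d(p_j,p_k)\approx2rs_n+2\log b_n(j,k).
\end{equation}

(i) Since $f_n$ is $(1/s_n)$-Lipschitz, $d(p_j,p_k)\ge s_nd_T(x_j,x_k)=2rs_n$. With \eqref{eq:diag}, this gives the lower bound. Suppose that a leaf $l$ of $\tilde\Lambda$ crosses $m_j$ and $m_k$. By Lemma \ref{lem:locate}(iii),
\[
d(p_j,p_k)\approx d\big(l_n(x_j),l_n(x_k)\big)=2rs_n,
\]
so $b_n(j,k)\approx1$.

(ii) Let $A$ be the axis of $\gamma$. Wherever $A$ crosses a polygon between non-adjacent sides $m_j$ and $m_k$, mark the corresponding segment $[x_j,x_k]\subset T_A$. For small $r$ the marked segments are disjoint. The complement of their interiors consists of straight points, and is compact modulo $\gamma$. By Lemma \ref{lem:cover}(ii), we can cut this complement into segments, each contained in the interior of $T_A\cap T_l$ for some leaf $l$ of $\tilde\Lambda$. This gives a $\gamma$-periodic subdivision of $T_A$ by points $y_\nu$.

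Put $z_\nu=l_n(y_\nu)$, where $l$ is a leaf for which $y_\nu$ is interior to $T_A\cap T_l$, chosen $\gamma$-equivariantly. By Lemma \ref{lem:locate}, the point $z_\nu$ is independent of $l$ up to a negligible error, and it lies within negligible distance of $A$. Part (i) of that lemma, applied to regular leaves just before and just after each $y_\nu$, shows that the projections of the $z_\nu$ to $A$ occur in order. Hence, summing over one period,
\[
\ell_{Z_n}(\gamma)\approx\sum_\nu d(z_\nu,z_{\nu+1}).
\]
Up to a negligible error, an unmarked segment contributes $s_n$ times its length in $T$. By \eqref{eq:diag}, a marked segment contributes $s_n$ times its length in $T$, plus $2\log b_n(j,k)$. The lengths in $T$ add up to $i(\eta,\gamma)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:tube} and Corollary \ref{cor:axes}}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
Part (i) is contained in Proposition \ref{prop:model}. For the other two parts, put $\Lambda=\Lambda(X,\eta)$ and fix the leaves $l^j$ as in Section \ref{subsec:expand}. For each $Z\in\env(X,\eta)$, choose a calibration as in \eqref{eq:calib}, and let $b(Z)$ be the resulting array. Let $\mathcal F\subset\A(\eta)$ be the face on which $a(j,k)=1$ whenever a leaf of $\Lambda$ joins the sides $j$ and $k$.

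Let $Z_n\in\env(X,\eta)$ be any sequence with $t_n=-h_\eta(Z_n)\to\infty$, and put $s_n=e^{t_n}$. By \eqref{eq:limit} and Lemma \ref{lem:limit}, the sequence $(Z_n,s_n)$ tends to $\eta$. So Proposition \ref{prop:expand} applies, with $b_n=b(Z_n)$. By part (i) of that proposition and Lemma \ref{lem:frieze}, the $b_n$ are bounded and their limit points lie in $\mathcal F$. In particular $\mathcal F$ is nonempty.

For each $Z$, let $a(Z)$ be a point of $\mathcal F$ nearest to $b(Z)$, and put $a_n=a(Z_n)$. Lemma \ref{lem:frieze} gives $a_n\approx b_n$. Therefore, for each closed curve $\gamma$,
\begin{equation}\label{eq:final}
\ell_{Z_n}(\gamma)\approx s_n\,i(\eta,\gamma)+2\log a_n(\gamma).
\end{equation}

Now consider $M_n=M(t_n,a_n)$. By Proposition \ref{prop:model}, the sequence $(M_n,s_n)$ tends to $\eta$ and is calibrated along $\lambda$. Apply Proposition \ref{prop:expand} to it, taking the $l^j$ to be the sides of the polygons of $\tilde\lambda$. The decorated polygons so obtained are exactly the $P(a_n)$. So \eqref{eq:final} also holds with $M_n$ in place of $Z_n$. By Proposition \ref{prop:stab},
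\begin{equation}\label{eq:final2}
\ds(Z_n,M_n)\approx0.
\end{equation}

We have proved \eqref{eq:final} and \eqref{eq:final2} for every sequence in $\env(X,\eta)$ with $t_n\to\infty$. The part of the envelope where $t$ is bounded is precompact. So the uniform estimates (ii) and (iii) follow by contradiction, as in the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:axes}]
Construct $M$ from the quadratic differential $q$ of $\phi$, which has no vertical or horizontal saddle connections. Then $\lambda$ is the repelling lamination, and $\phi X_t=X_{t+\log K}$. The construction of $M$ is natural, so
\[
\phi M(t,a)=M(t+\log K,\phi_*a),
\]
where $\phi_*$ is induced by the permutation of polygons and sides. Thus the tube is $\phi$-invariant. It is closed, because $\A(\eta)$ is compact and $h_\eta(M(t,a))=-t$. If $\phi$ fixes all sides, then $\phi_*$ is the identity and the tube lies in $\Min(\phi)$.

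Conversely, let $Z\in\Min(\phi)$. Since $\ell_{\phi Z}(\lambda)=K\ell_Z(\lambda)$, the $\phi$-translates of a geodesic from $Z$ to $\phi Z$ form a geodesic line that stretches $\lambda$. This line converges to $[\eta]$, so $\phi^nZ\in\env(Z,\eta)$ for $n\ge0$. By Theorem \ref{thm:tube}(ii), the distance from $\phi^nZ$ to the tube tends to zero. That distance does not depend on $n$. Hence $Z$ lies in the tube.

If $\eta$ is maximal, then $\A(\eta)$ is a point and the tube is a single line, which is the only axis. Suppose that $\eta$ is not maximal, and pass to a power of $\phi$ that fixes all sides. Every line $M(\cdot,a)$ is then an axis.

If $\eta$ is not orientable, these lines are pairwise disjoint and $\A(\eta)$ has positive dimension. If $\eta$ is orientable, then every polygon has an even number $\kappa$ of sides and $\sum(\kappa-2)=4g-4$. So $\dim\A(\eta)=\sum(\kappa-3)\ge2$. By Proposition \ref{prop:model}(iv), two lines can meet only if their parameters lie in the same orbit of a one-parameter group. In both cases there are uncountably many disjoint axes.
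\end{proof}

\end{document}
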